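\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Rebuild}{\mathsf{Rebuild}}
\newcommand{\Extract}{\mathsf{Extract}}
\DeclareMathOperator{\poly}{poly}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}
\newtheorem{question}[theorem]{Question}

\title{The Optimal Approximation Ratio for Dynamic Dominating Set\\ in Uniformly Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The dynamic \emph{minimum dominating set (MDS)} problem asks to keep a small dominating set of an $n$-vertex graph while edges are inserted and deleted. For graphs of arboricity at most $\alpha$, Bukov and Solomon recently obtained a ratio approaching $6\alpha+2$, with amortized update time $O(\alpha\log n)$ for unit costs. They asked whether the best static ratio $\alpha+1$, or even the hardness threshold $\alpha$, can be reached dynamically.

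We reach the threshold. For every $\alpha\ge3$ and constant $\eps>0$, we deterministically maintain a {\bf $(1+\eps)\alpha$-approximate} MDS of an unweighted graph with amortized update time $O(\alpha\log\log n+\log n)$, or with {\bf worst-case} update time $\alpha\cdot\poly(\log n)$. No constant ratio below $\alpha$ is achievable in polynomial time under the unique games conjecture.

Two ingredients settle further questions. The first is a static $\alpha$-approximation for weighted MDS, which closes the gap between $\alpha$ and $\alpha+1$ for all $\alpha\ge3$. The second is a deterministic $(1+\eps)f$-approximation for dynamic weighted set cover of frequency $f$ with {\bf optimal} amortized update time $O(f)$. The previous bounds were $O(f\log f)$ deterministically and $O(f\log^*f)$ with randomization.
\end{abstract}

\clearpage
\tableofcontents
\clearpage

\section{Introduction}

A \emph{dominating set} of an $n$-vertex graph $G=(V,E)$ is a set of vertices that meets every closed neighborhood. In the \emph{minimum dominating set (MDS)} problem, vertices have costs $c_v\in[1/C,1]$ and we seek a dominating set of least cost. This is a special case of \emph{minimum set cover (MSC)}, where a universe of elements must be covered by a cheapest subfamily of given sets. The \emph{frequency} $f$ of an MSC instance is the largest number of sets containing one element.

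\medskip\noindent{\bf Uniformly sparse graphs.~}
The \emph{arboricity} of a graph is the least number of forests that cover its edges. For arboricity at most $\alpha$, Bansal and Umboh~\cite{BU17} gave a $3\alpha$-approximation for MDS, and ruled out the ratio $\alpha-\eps$ under the unique games conjecture. The best upper bound we know of is $\alpha+1$, due to Sun~\cite{Sun21}. In the distributed setting, Dory, Ghaffari and Ilchi~\cite{DGI22} obtained $(1+\eps)(2\alpha+1)$ deterministically and $\alpha+O(\log\alpha)$ in expectation.

\medskip\noindent{\bf The dynamic setting.~}
Here the graph starts with no edges and changes one edge at a time. In general graphs, logarithmic approximations can be maintained in time $O(\Delta\log n)$, where $\Delta$ bounds the degree~\cite{HIPS19,SU23,SUZ24}.\footnote{Throughout, $\eps>0$ is a constant, and time bounds hide factors polynomial in $1/\eps$.} If the arboricity never exceeds $\alpha$, the algorithm of Bukov and Solomon~\cite{BS26} has ratio $(1+\eps)(6\alpha+2)$ and amortized update time $O(\alpha\log(Cn))$. Bosek et al.~\cite{BNPZ26} maintain an $O(\alpha^2)$-approximation of the optimum size in $\poly(\alpha)\log n$ expected amortized time. The first open problem of~\cite{BS26} concerns the ratio.

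\begin{tcolorbox}[width=\linewidth,sharp corners=all,colback=white!95!black]
\begin{question}\label{q1}
Can an efficient dynamic algorithm achieve ratio $\alpha+1$, or even approach $\alpha$?
\end{question}
\end{tcolorbox}

That paper also asks for worst-case bounds, for an update time free of $C$, and for a smaller dependence on $n$.

Dynamic MDS algorithms rest on dynamic MSC algorithms, where elements are inserted and deleted. For ratio $(1+\eps)f$, the amortized update time went from $O(f\log(Cn))$~\cite{BHN19} to $O(f^2+f\log C)$~\cite{BHNW21}. Bukov, Solomon and Zhang~\cite{BSZ25} then obtained $O(f\log f+f\log C)$ deterministically and $O(f\log^*f+f\log C)$ with randomization. Reading an inserted element takes $\Theta(f)$ time, and they left open whether this can be matched.

\subsection{Our Contribution}

Our main theorem answers Question~\ref{q1} for unweighted graphs.

\begin{theorem}\label{thm:main}
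Let $\alpha\ge3$ and let $\eps>0$ be a constant. In an unweighted dynamic graph of arboricity at most $\alpha$, a $(1+\eps)\alpha$-approximate MDS can be maintained deterministically with
\begin{enumerate}
\item[(a)] amortized update time $O(\alpha\log\log n+\log n)$, or
\item[(b)] worst-case update time $\alpha\cdot\poly(\log n)$.
\end{enumerate}
\end{theorem}

For small $\eps$ this ratio is below the best static one, so we first need a better static algorithm.

\begin{theorem}\label{thm:static}
For every $\alpha\ge3$, weighted MDS has a deterministic polynomial-time $\alpha$-approximation in graphs of arboricity at most $\alpha$. The natural LP relaxation has integrality gap at most $\alpha$ in these graphs, and in particular at most $3$ in planar graphs.
\end{theorem}

The dynamic part of our algorithm also resolves the problem left open in~\cite{BSZ25}.

\begin{theorem}\label{thm:sc}
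For every constant $\eps>0$, a $(1+\eps)f$-approximate weighted MSC can be maintained deterministically with amortized update time $O(f)$.
\end{theorem}

The same data structure answers two more questions of~\cite{BS26}, for arbitrary costs.

\begin{corollary}\label{cor:weighted}
An $O(\alpha)$-approximate weighted MDS can be maintained deterministically with amortized update time $O(\alpha\log\log n)$.
\end{corollary}

\noindent{\bf Remarks.}
\begin{itemize}
\item The dependence on $1/\eps$ is polynomial. Replacing $\eps$ by $\eps/\alpha$ in Theorem~\ref{thm:main} gives ratio $\alpha+\eps$ in amortized time $\poly(\alpha)\log n$.
\item Since $\alpha$ is only an upper bound, graphs of arboricity $1$ or $2$ are covered with $\alpha=3$.
\item The strongest goal posed in~\cite{BS26} is a ratio approaching $\alpha$ with worst-case time $O(\alpha)$. Theorem~\ref{thm:main}(b) misses it by a polylogarithmic factor, and it needs unit costs.
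\end{itemize}

\subsection{Perspective}

The static algorithms with ratio close to $\alpha$ are hard to run dynamically. Sun's algorithm relies on a reverse-delete phase, and our static algorithm needs a nearly optimal LP solution. We maintain neither. We instead maintain a coarse dual solution that takes care of all but $O(\alpha\cdot\OPT)$ vertices. The remaining instance is small enough to be solved from scratch at regular intervals.

For set cover, the bottleneck has been the handling of insertions. The algorithms of~\cite{BHN19,BHNW21,BSZ25} keep the dual solution feasible. So they either give a new element too little weight and revisit it later, or they make room for it in up to $f$ sets. We let the new element violate feasibility, and count its weight as an error in the same way as the weight of a deleted element.

\subsection{Organization}

Section~\ref{sec:prelim} gives background and Section~\ref{sec:overview} outlines the ideas. Section~\ref{sec:round} proves Theorem~\ref{thm:static}. Section~\ref{sec:packing} presents the dynamic dual solution, and Section~\ref{sec:mds} turns it into a dominating set. Sections~\ref{sec:amortized} and~\ref{sec:worst} contain the amortized and worst-case analyses. Section~\ref{sec:conclusion} lists open problems.

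\section{Preliminaries and Previous Approaches}\label{sec:prelim}

We write $N[v]$ for the closed neighborhood of $v$, $\tau_v=\min_{s\in N[v]}c_s$, and $x(A)=\sum_{v\in A}x_v$. The bound $\alpha$ is an integer known to the algorithm. We assume $\eps\le1/10$ and prove ratios of the form $1+O(\eps)$; rescaling $\eps$ gives the theorems. We use a word RAM with words of $\Omega(\log(Cn))$ bits. As in earlier work, arithmetic on weights and rounding to a power of $1+\eps$ take constant time. We allow preprocessing time $O(m\log(Cn))$ for MSC with $m$ sets, and $n\alpha\cdot\poly(\log(Cn))$ for MDS.

\subsection{The Primal-Dual Framework}

A \emph{packing} is a vector $y\ge0$ with $y(N[s])\le c_s$ for all $s$. Summing these constraints over an optimal solution gives $y(V)\le\OPT$. The same holds for MSC, with one constraint per set. For unit costs we use the lower bound
\[
\Pi=\max\{\,y(V): y\text{ is a packing and }y_v\le1/\alpha\text{ for all }v\,\}.
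\]

\begin{lemma}\label{lm:stable}
$\Pi\le\OPT$, and an edge update changes $\Pi$ by at most $2/\alpha$.
\end{lemma}
\begin{proof}
The first claim was just shown. For the second, a packing of either graph becomes a packing of the other when the two endpoints are given value zero.
\end{proof}

\subsection{Orientations}

Rooting each of the $\alpha$ forests gives an orientation with out-degrees at most $\alpha$. We call it the \emph{ideal orientation} and use it only in proofs. Our algorithms use the following known results.

\begin{theorem}\label{thm:orient}
In a dynamic graph of arboricity at most $\alpha$, an orientation with out-degrees at most $D=O(\alpha)$ can be maintained deterministically. The time and the number of edge flips per update can be made (a) $O(\log\log n)$ amortized~\cite{Or26}, or (b) $\poly(\log n)$ in the worst case~\cite{CCH24}.
\end{theorem}

Part (a) analyzes the algorithm of Brodal and Fagerberg~\cite{BF99}; see~\cite{HW26,It26} for related recent progress. We may assume $D\ge\alpha$. Constants hidden in $O(\eps)$ depend only on $D/\alpha$.

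\subsection{Ideas Taken from Previous Work}

Keeping deleted elements as dead weight, and rebuilding the heaviest levels by water-filling, are due to Bhattacharya, Henzinger and Nanongkai~\cite{BHN19}. Stopping the primal-dual process at weight about $\eps/\alpha$ and treating the remaining vertices separately comes from~\cite{DGI22}. We combine the two parts by a local ratio argument~\cite{BE85} and recompute periodically as in~\cite{GP13}. Our watch lists are a variant of the forgotten neighbors of~\cite{BS26}, analyzed with the potential of~\cite{BF99}. Running one background process per level follows~\cite{BHNW21,SUZ24}.

\section{Technical Overview}\label{sec:overview}

\paragraph{Rounding.}
Given an LP solution $x$, a standard method picks each vertex $s$ with probability $\min(1,\alpha x_s)$ and then repairs the undominated vertices (see, e.g.,~\cite{SS12}). The first step may already use the whole budget. We lower the probability to $1-(1-\alpha x_s)^{2/3}$ when $\alpha x_s<1$, and let $s$ share the saving among itself and its out-neighbors. A vertex that receives little saving turns out to be almost certainly dominated, so the savings pay for all repairs.

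\paragraph{Insertions as errors.}
A new element gets the weight $t$ that it could have \emph{if all heavier elements were cut down to $t$}. We do not actually cut them. The resulting overload is harmless while new elements carry a small fraction of the total weight, since we can omit them from the lower bound. When that fraction grows, we choose a threshold $t$, cut all heavier weights down to $t$, and run water-filling from there. The insertion rule guarantees that this starting point is feasible. Each update creates at most one erroneous element and a rebuild creates none, which gives $O(f)$ amortized time.

\paragraph{The residual instance.}
For MDS we cap all weights at about $\eps/D$, so a vertex can ignore the weights of its $D$ out-neighbors. Let $Y$ be the total weight. The tight vertices dominate all but $O(\alpha Y)$ vertices, which we call \emph{residual}. We cannot afford to scan the neighborhoods of the residual vertices. However, a vertex with little load and at most about $\alpha$ residual neighbors is irrelevant to the bound $\Pi$. A second, asymmetric orientation finds all other vertices quickly. We solve the resulting instance in time $O(\alpha^2Y)$, and by Lemma~\ref{lm:stable} the answer can be used for $\eps\alpha Y$ updates.

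\section{Rounding with Ratio \texorpdfstring{$\alpha$}{alpha}}\label{sec:round}

The dynamic algorithm will need a version in which vertices may be only partly covered by $x$.

\begin{lemma}\label{lm:round}
Let $\alpha\ge3$, and let $G$ have arboricity at most $\alpha$ and nonnegative costs. Let $R\subseteq V$, let $x\ge0$, and put $z_v=\max(0,1-x(N[v]))$. There is a set $Q$ dominating $R$ with
\[
c(Q)\le\alpha\sum_{s}c_sx_s+\sum_{v\in R}\tau_vz_v .
\]
\end{lemma}
\begin{proof}
Put $t_s=\min(1,\alpha x_s)$ and $q_s=(1-t_s)^{2/3}$. Pick each $s$ independently with probability $1-q_s$. Then add a cheapest member of $N[v]$ for every undominated $v\in R$. The \emph{saving} of $s$ is
\[
\sigma_s=t_s-(1-q_s)=q_s\bigl(1-(1-t_s)^{1/3}\bigr)\ge0 .
\]
Let $I_v$ consist of $v$ and its in-neighbors in the ideal orientation. We claim that
\begin{equation}\label{eq:fail}
\prod_{s\in N[v]}q_s\le z_v+\frac1{\alpha+1}\sum_{s\in I_v}\sigma_s .
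\end{equation}
Each $s$ lies in at most $\alpha+1$ sets $I_v$, and $\tau_v\le c_s$ for each of them. So \eqref{eq:fail} bounds the expected cost by $\sum_sc_s(1-q_s+\sigma_s)+\sum_{v\in R}\tau_vz_v$. Since $1-q_s+\sigma_s=t_s\le\alpha x_s$, this proves the lemma.

To prove \eqref{eq:fail}, assume $t_s=\alpha x_s<1$ on $N[v]$, since otherwise the left side is zero. Put $z=z_v$, $\delta=x(I_v)$ and $q=\prod_{s\in I_v}q_s$. Using $q_s\le e^{-2t_s/3}$ and $2\alpha/3\ge2$, we get
\begin{equation}\label{eq:q}
q\le e^{-2\delta},\qquad\text{and}\qquad q\le q_s\,e^{2t_s/3}\,e^{-2\delta}\quad\text{for every }s\in I_v .
\end{equation}
The values $t_s$ of the out-neighbors of $v$ sum to at least $\alpha(1-z-\delta)$. Pad them with zeros to exactly $\alpha$ values. By the AM--GM inequality, the product of the corresponding $q_s$ is at most $\min(1,z+\delta)^{2\alpha/3}\le(z+\delta)^2$. As $z\le1$,
\begin{equation}\label{eq:out}
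\prod_{s\in N[v]}q_s\le(z+\delta)^2q\le z(1+2\delta)e^{-2\delta}+\delta^2q\le z+\delta^2q .
\end{equation}

Next, for $t\in[0,1]$ we have
\[
1-(1-t)^{1/3}\ge t\Bigl(\frac13+\frac t9+\frac{5t^2}{81}\Bigr)\ge\frac t4\,e^{2t/3}.
\]
The first step truncates a series with positive terms. For the second, the function $(\frac13+\frac t9+\frac{5t^2}{81})e^{-2t/3}$ decreases on $[0,1]$, and its value at $1$ is $\frac{41}{81}e^{-2/3}>\frac14$. Together with \eqref{eq:q}, this gives $\sigma_s\ge t_sqe^{2\delta}/4$ for $s\in I_v$. Since $e^{2\delta}\ge2e\delta$ and $e/2>4/3$,
\[
\sum_{s\in I_v}\sigma_s\ge\frac{\alpha\delta}4\,qe^{2\delta}\ge\frac{e\alpha}2\,\delta^2q\ge(\alpha+1)\delta^2q .
\]
With \eqref{eq:out}, this is \eqref{eq:fail}.
\end{proof}

The proof bounds the multilinear expression $\sum_sc_s(1-q_s)+\sum_{v\in R}\tau_v\prod_{s\in N[v]}q_s$. So the method of conditional expectations finds $Q$ deterministically. We fix the vertices in any order, after computing the suffix products of the $q_s$ for each $v\in R$. Given the cheapest neighbors, the time is linear in the size of the incidence graph between $R$ and the support of $x$.

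\begin{proof}[Proof of Theorem~\ref{thm:static}]
Apply Lemma~\ref{lm:round} with $R=V$ to an optimal solution of the LP $\min\{\sum_sc_sx_s: x\ge0,\ x(N[v])\ge1\text{ for all }v\}$. All $z_v$ are zero, which bounds the integrality gap. For the algorithm, scale the costs to integers and use enough bits to make the total numerical error less than $1$. Then $c(Q)<\alpha\cdot\OPT+1$, and so $c(Q)\le\alpha\cdot\OPT$.
\end{proof}

\section{Our Dynamic Packing Algorithm}\label{sec:packing}

In this section the input is a dynamic MSC instance with at most $n$ elements at any time. Let $\beta=1+\eps$, let $K$ be the least power of $\beta$ that is at least $2/\eps$, and let $\eta=\eps/K$. An element $e$ may come with a \emph{cap} $u_e$, which is a power of $\beta$ between $1/\poly(Cn)$ and $1$. Otherwise $u_e=\infty$.

\paragraph{Records.}
Every insertion creates a \emph{record} $e$. It stores the list $S_e$ of sets containing the element, and a weight $y_e\le u_e$ that is a power of $\beta$. We write $e\in s$ if $s\in S_e$. A record is \emph{fresh} when created, becomes \emph{settled} when a rebuild processes it, and becomes \emph{dead} when its element is deleted. Fresh and settled records are \emph{live}. Fresh and dead records are \emph{erroneous}.

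Let $Y$ be the total weight of all records, and $Z$ that of the erroneous ones. Let $W_s$ be the total weight of all records in $s$. The family of \emph{tight} sets is $T=\{s:W_s\ge c_s\}$.

\paragraph{Offers.}
For a set $s$ define
\[
g_s(t)=t+\sum_{\text{live }e\in s}\min(y_e,t).
\]
This is the load that $s$ would have if it gained an element of weight $t$ and all its weights were cut down to $t$. The function is increasing, and $g_s(\beta t)\le\beta g_s(t)$. Each set keeps an \emph{offer} $b_s$, which is a power of $\beta$ with
\begin{equation}\label{eq:offer}
(1+\eps)c_s\le g_s(b_s)\le(1+5\eps)c_s .
\end{equation}
Lemma~\ref{lm:offer} shows how to maintain it.

\subsection{Invariants}

\begin{invariant}[Room Invariant]\label{inv:room}
For every set $s$ and every $t>0$,
\[
\sum_{\text{settled }e\in s}\min(y_e,t)\;+\;t\cdot\bigl|\{\text{fresh }e\in s:y_e\ge t\}\bigr|\;\le\;(1+5\eps)c_s .
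\]
\end{invariant}

\begin{invariant}[Cover Invariant]\label{inv:cover}
Every live record $e$ with $y_e<u_e$ has a set $s\in S_e$, called its \emph{witness}, such that
\[
\sum_{r\in s:\ y_r\le Ky_e}\min(y_r,y_e)\ge c_s .
\]
The sum includes dead records.
\end{invariant}

\begin{invariant}[Error Invariant]\label{inv:error}
After each update has been processed, $Z\le2\eps Y$.
\end{invariant}

The factor $2$ in the last invariant is needed only in Section~\ref{sec:worst}.

\subsection{Approximation Guarantee}

\begin{lemma}\label{lm:basic}
Suppose the invariants hold. Then:
\begin{enumerate}
\item[(i)] the settled records in any set $s$ weigh at most $(1+5\eps)c_s$;
\item[(ii)] every live record is at its cap or lies in a tight set;
\item[(iii)] $c(T)\le fY$.
\end{enumerate}
In particular, if there are no caps, then $T$ is a $(1+O(\eps))f$-approximate set cover.
\end{lemma}
\begin{proof}
For (i), take $t$ large in Invariant~\ref{inv:room}. For (ii), every witness is tight. For (iii), $c(T)\le\sum_sW_s\le fY$. Finally, (i) and Invariant~\ref{inv:error} give $(1-2\eps)Y\le Y-Z\le(1+5\eps)\OPT$.
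\end{proof}

\subsection{Algorithm Description}

\paragraph{Insertion.} Create a fresh record $e$ of weight $y_e=\min(u_e,\min_{s\in S_e}b_s)$.

\paragraph{Deletion.} Mark the record as dead, without changing its weight.

\begin{lemma}\label{lm:update}
Insertions and deletions preserve Invariants~\ref{inv:room} and~\ref{inv:cover}.
\end{lemma}
\begin{proof}
A deletion only removes terms in Invariant~\ref{inv:room}, and it changes no sum in Invariant~\ref{inv:cover}.

Consider the insertion of $e$, and let $g_s$ refer to the state before it. The left side of Invariant~\ref{inv:room} changes only for $s\in S_e$ and $t\le y_e$. There it is at most $g_s(t)\le g_s(b_s)\le(1+5\eps)c_s$.

Old witnesses remain valid. If $y_e<u_e$, choose $s\in S_e$ with $b_s=y_e$. The sum of $\min(y_r,y_e)$ over the live $r\in s$, including $e$, is $g_s(b_s)\ge(1+\eps)c_s$. By Invariant~\ref{inv:room} with $t=Ky_e$, at most $2c_s/(Ky_e)$ of these records weigh more than $Ky_e$. They contribute at most $2c_s/K\le\eps c_s$, so $s$ is a witness for $e$.
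\end{proof}

Let $M(t)$ be the number of records of weight at least $t$, and let $U(t)$ be the number of erroneous ones among them. A power $t$ of $\beta$ is \emph{critical} if $U(Kt)>\eta M(t)$. Both counts are constant on each interval $(t/\beta,t]$, and
\begin{equation}\label{eq:integral}
\int_0^\infty U(Kt)\,dt=\frac ZK,\qquad\int_0^\infty M(t)\,dt=Y .
\end{equation}
Hence a critical threshold exists if $Z>\eps Y$. One also exists if more than $n$ records are erroneous: they are then a majority, so every small enough $t$ is critical.

After each update, as long as one of these two conditions holds, we call $\Rebuild(t)$ for the largest critical $t$. This enforces Invariant~\ref{inv:error}.

\subsection{Rebuilding}

The procedure $\Rebuild(t)$ has three steps.
\begin{enumerate}
\item Discard the dead records of weight at least $Kt$.
\item Give weight $t$ to every live record of weight at least $t$. Mark these records as settled, and call them \emph{rising}. The \emph{level} of a set is the weight of its live records, plus $\min(y_r,t)$ for each of its dead records $r$.
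\item While there are rising records, do the following. Stop each one that is at its cap or lies in a set $s$ of level at least $c_s$. Then multiply the weights of the remaining ones by $\beta$.
\end{enumerate}
The procedure creates no erroneous record, and it settles or discards at least $U(Kt)$ of them. So the loop above terminates.

\begin{lemma}\label{lm:rebuild}
For any power $t$ of $\beta$, $\Rebuild(t)$ preserves Invariants~\ref{inv:room} and~\ref{inv:cover}.
\end{lemma}
\begin{proof}
Consider Invariant~\ref{inv:room} for a set $s$ and a threshold $t'$. If $t'\le t$, each processed record contributes $t'$ both before and after, so nothing changes. If $t'>t$, no fresh record contributes any more, and it suffices to bound the settled weight in $s$. If no record of $s$ rose above $t$, this weight equals the old left side at threshold $t$. Otherwise the level of $s$ was below $c_s$ just before its last increase, and so it is now below $\beta c_s$.

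For Invariant~\ref{inv:cover}, first let $e$ be an unprocessed live record with witness $s$. Then $y_e<t$. Every record in its sum weighs less than $Kt$, so none is discarded. Step~2 may lower some of their weights to $t$, which keeps them in the sum and leaves their terms unchanged. The level of $s$ is then at least this sum, hence at least $c_s$. So no record of $s$ rises, and $s$ remains a witness.

Now let $e$ be a processed record that was stopped at weight $p\ge t$ by a set $s$. All rising records of $s$ stop with it, so the live records of $s$ weigh at most $p$. Its dead records weigh less than $Kt\le Kp$. Thus the sum in Invariant~\ref{inv:cover} is at least the level of $s$, and $s$ is a witness for $e$.
\end{proof}

\section{From Packings to Dominating Sets}\label{sec:mds}

In this section all costs are $1$ and $\alpha\ge3$. We maintain the orientation of Theorem~\ref{thm:orient}. Each vertex acts as a set and as an element. The list $S_v$ consists of $v$ and its out-neighbors, so $f=D+1$. Every element has cap $u$, the largest power of $\beta$ that is at most $\eps/D$. Initially all records are settled with weight $u$. Whenever $S_v$ changes, we delete the element $v$ and insert it again. We write $y_v$ for the weight of the live record of $v$.

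If $v\in N[s]$ but $s\notin S_v$, then $v$ is an out-neighbor of $s$. Therefore
\begin{equation}\label{eq:ignored}
\sum_{v\in N[s]:\ s\notin S_v}y_v\le Du\le\eps .
\end{equation}
By Lemma~\ref{lm:basic}(i), the settled weights divided by $1+6\eps$ form a packing, and its values are at most $1/\alpha$. Hence
\begin{equation}\label{eq:Y}
Y\le\frac{1+6\eps}{1-2\eps}\,\Pi\le2\Pi .
\end{equation}

We need one more structure, which is maintained in Lemmas~\ref{lm:watch} and~\ref{lm:watchwc}.

\begin{definition}
\emph{Watch lists} of size $\kappa\alpha$, where $\kappa\ge1$, are sets $L(v)\subseteq V$ of at most $\kappa\alpha$ vertices each, such that every vertex $s$ belongs to $L(v)$ for all but at most $(1+\eps)\alpha$ of its neighbors $v$.
\end{definition}

\subsection{The Residual Instance}

Let $R=\{v:S_v\cap T=\emptyset\}$ be the set of \emph{residual} vertices. Then $T$ dominates $V\setminus R$. Every residual vertex has weight $u$ by Lemma~\ref{lm:basic}(ii), so $|R|\le Y/u$.

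Call $s$ a \emph{candidate} if $s\in R$, or $W_s\ge\eps$, or $s$ lies in the watch lists of at least $\eps\alpha$ residual vertices. For every vertex $s$ put
\[
m_s=W_s-u\cdot|\{v\in R:s\in S_v\}|,\qquad c'_s=\max(0,1-m_s).
\]
Every $s\in T$ is a candidate with $m_s=W_s\ge1$, so $c'_s=0$. Define
\[
P=\max\{\,y'(R):y'\in[0,1/\alpha]^R,\ \ y'(N[s]\cap R)\le c'_s\text{ for every candidate }s\,\}.
\]

\begin{lemma}\label{lm:residual}
In time $O(\kappa^3\alpha^2Y)$ we can find a set $Q'$ of candidates that dominates $R$ and has $c'(Q')\le\alpha P+O(\eps)\alpha Y$.
\end{lemma}
\begin{proof}
We keep a list of the records of weight $u$, and a list of the vertices with $W_s\ge\eps$. Their sizes are at most $Y/u$ and $fY/\eps$, both $O(\alpha Y)$. Scanning the lists $S_v$ of the former gives $R$. Scanning the watch lists of $R$ then gives the remaining candidates, of which there are $O(\kappa\alpha Y)$. Every edge between $R$ and a candidate is an out-edge of some candidate. So we can list these edges, and compute $c'$ on the candidates, in time $O(\kappa\alpha^2Y)$.

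\emph{Case 1: $\alpha\ge\eps^{-2}$.} Go over the candidates once, and take $s$ if $N[s]$ contains more than $\alpha c'_s$ residual vertices that are still undominated. The cost is at most $|R|/\alpha\le Y/(\alpha u)$. Since $1/(\alpha u)\le\beta D/(\eps\alpha)$ and $1/\eps\le\eps\alpha$, this is $O(\eps)\alpha Y$. Then take each residual vertex that is left undominated. Giving these vertices value $1/\alpha$ is feasible for $P$, so there are at most $\alpha P$ of them.

\emph{Case 2: $\alpha<\eps^{-2}$.} Now $\alpha$ is a constant. By LP duality, $P$ is the minimum of the convex function
\[
\phi(x)=\sum_sc'_sx_s+\frac1\alpha\sum_{v\in R}\max(0,1-x(N[v]))
\]
over all $x$ with values in $[0,1]$ that are supported on the candidates. Every $N[s]$ contains at most $1/u+D=O(1)$ residual vertices, because $W_s<1$ whenever $s\in S_v$ for some $v\in R$. So the subgradients of $\phi$ have coordinates $O(1)$. Thus the Lipschitz constant of $\phi$ and the diameter of its domain are both $O(\sqrt{\kappa Y})$. After $k$ steps, projected subgradient descent has error at most their product divided by $\sqrt k$~\cite[Theorem~3.2]{Bub15}. Hence $O(\kappa^2)$ steps, each taking time $O(\kappa Y)$, give $x$ with $\phi(x)\le P+\eps Y$.

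Apply Lemma~\ref{lm:round} with cost $c'$ on the candidates and cost $1$ elsewhere. Each $v\in R$ is a candidate, so $\tau_v\le1$ is attained by a candidate. We get $c'(Q')\le\alpha\phi(x)$ in linear time. Numerical errors are below $\eps Y$ with $O(\log n)$ bits of precision, since $Y\ge u$.
\end{proof}

The procedure $\Extract$ computes $Q'$ and returns the dominating set $Q=T\cup Q'$.

\subsection{Approximation Guarantee}

\begin{lemma}\label{lm:extract}
$|Q|\le(1+O(\eps))\,\alpha\Pi$.
\end{lemma}
\begin{proof}
Let $V_0$ be the set of non-residual vertices whose live record is settled. Every $s$ satisfies $1\le m_s+c'_s$, and $m_s$ counts only erroneous records and records of $V_0$. Hence
\[
|Q|\le c'(Q')+fZ+\sum_{s\in Q}y(N[s]\cap V_0).
\]
We bound the last sum using the ideal orientation. For each $s\in Q$, the terms of $s$ and its out-neighbors add up to at most $(\alpha+1)u\le2\eps$. Each $v\in V_0$ occurs at most $\alpha$ times as an in-neighbor. By Lemma~\ref{lm:residual} and Invariant~\ref{inv:error},
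\begin{equation}\label{eq:upper}
(1-2\eps)|Q|\le\alpha\bigl(y(V_0)+P\bigr)+O(\eps)\alpha Y .
\end{equation}

Now combine $y$ on $V_0$ with an optimal $y'$ on $R$. All values are at most $1/\alpha$. By Lemma~\ref{lm:basic}(i) and \eqref{eq:ignored}, the vertices of $V_0$ put at most $\min(m_s,1+5\eps)+\eps$ on $N[s]$.
\begin{itemize}
\item If $s$ is a candidate, then $R$ adds at most $c'_s$. The total is at most $1+6\eps$.
\item Otherwise $m_s<\eps$, $s\notin R$, and $s$ has at most $\eps\alpha+(1+\eps)\alpha$ residual neighbors. The total is at most $2\eps+(1+2\eps)$.
\end{itemize}
So $y(V_0)+P\le(1+6\eps)\Pi$. The lemma follows from \eqref{eq:upper} and \eqref{eq:Y}.
\end{proof}

Between calls to $\Extract$, we add both endpoints of every updated edge to the solution.

\begin{corollary}\label{cor:stale}
Suppose $Q$ was extracted from the state $j$ updates ago, where $j\le O(\eps)\alpha\Pi$ for the value of $\Pi$ either then or now. Then the current solution is a $(1+O(\eps))\alpha$-approximate MDS.
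\end{corollary}
\begin{proof}
A vertex whose neighborhood has changed dominates itself, and $Q$ dominates the others. The size is at most $|Q|+2j$, and $\alpha\Pi$ has changed by at most $2j$ by Lemma~\ref{lm:stable}.
\end{proof}

\section{Amortized Runtime Analysis}\label{sec:amortized}

\subsection{Offers}

A \emph{change} at $s$ is the insertion, deletion or reweighting of a live record of $s$.

\begin{lemma}\label{lm:offer}
Condition \eqref{eq:offer} can be maintained in $O(1)$ amortized time and $O(\log n)$ worst-case time per change.
\end{lemma}
\begin{proof}
To \emph{recompute} $b_s$, set it to the least power of $\beta$ with $g_s(b_s)\ge(1+2\eps)c_s$. Then $g_s(b_s)\le\beta(1+2\eps)c_s$. A change alters $g_s(b_s)$ by at most $b_s$, so \eqref{eq:offer} survives $\eps c_s/b_s$ changes. We recompute as soon as this number is exceeded.

If $s$ has $k$ live records, then $g_s(t)\le(k+1)t$, so $b_s\ge c_s/(k+1)$. Let $t_0$ be the least power of $\beta$ above $2c_s$. We maintain $g_s(t_0)$. We also count the live records of $s$ of each weight between $c_s/(n+1)$ and $t_0$, treating larger weights as $t_0$. For a power $t$ of $\beta$,
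\[
g_s(t/\beta)=g_s(t)-(t-t/\beta)\bigl(1+|\{\text{live }e\in s:y_e\ge t\}|\bigr).
\]
So a downward scan from $t_0$ finds the new $b_s$ in time $O(1+\log(t_0/b_s))$. This is both $O(\log n)$ and $O(c_s/b_s)$. Charge it to the more than $\eps c_s/b_s$ changes that precede the next recomputation. The last recomputation costs $O(k+1)$, and is charged to the insertions of the $k$ records.
\end{proof}

\subsection{Rebuild}

There are never more than $4n$ records. By Invariant~\ref{inv:cover}, a live record below its cap weighs at least $1/(4Cn)$, and dead records keep their weight. So all weights and thresholds that occur lie among $O(\log(Cn))$ powers of $\beta$. We keep one bucket of records per weight. A bit vector of $O(1)$ words lets us find the next nonempty bucket in constant time.

\begin{lemma}\label{lm:time}
$\Rebuild(t)$ takes time $O(fM(t))$ and makes $O(fM(t))$ changes, not counting the work on offers. The largest critical threshold $t$ can be found in time $O(M(t))$.
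\end{lemma}
\begin{proof}
Steps~1 and~2, and the initial levels of the sets involved, need only the values $W_s$ and one scan of the records of weight at least $t$.

We simulate Step~3 as in~\cite{BHN19}. When the rising records have common weight $p$, the level of $s$ is $F_s+k_sp$, where $k_s$ counts its rising records and $F_s$ accounts for the rest. Each set with $k_s>0$ waits in the bucket of the first value of $p$ at which its level reaches $c_s$. Each rising record waits in the bucket of its cap, if it has one. We visit the nonempty buckets in increasing order. Stopping a record updates at most $f$ sets, in constant time each, and only final weights are written.

For the largest critical $t$, the value $Kt$ is the weight of an erroneous record, as otherwise $\beta t$ would be critical too. So we find $t$ by moving two pointers down the nonempty buckets, one for $U(Kt)$ and one for $M(t)$.
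\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sc}]
The ratio follows from Lemmas~\ref{lm:basic}, \ref{lm:update} and~\ref{lm:rebuild}. An update takes time $O(f)$ and creates at most one erroneous record. A rebuild at a critical $t$ removes more than $\eta M(t)$ erroneous records and creates none. By Lemmas~\ref{lm:offer} and~\ref{lm:time}, its cost is $O(f/\eta)=O(f)$ for each record removed. The set $T$ is updated along with the values $W_s$. The same time bound holds with caps.
\end{proof}

\subsection{Watch Lists}

Let $B$ be the bipartite graph with a left and a right copy of $V$, in which left $v$ is joined to right $s$ whenever $vs\in E$. The ideal orientation shows that any $k$ vertices of $B$ span at most $\alpha k$ edges.

\begin{lemma}\label{lm:watch}
Watch lists of size $8\alpha/\eps$ can be maintained in $O(\log n)$ amortized time.
\end{lemma}
\begin{proof}
We orient $B$, and let $L(v)$ be the out-neighborhood of left $v$. New edges point to the right. While some left vertex has out-degree above $8\alpha/\eps$, or some right vertex has out-degree above $(1+\eps)\alpha$, we \emph{reset} that vertex by reversing all its out-edges. When this ends, we have valid watch lists. The time is linear in the number of updates and flips.

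For the analysis we keep a \emph{reference} orientation, with out-degree limits $2\alpha$ on the left and $\alpha$ on the right. Its new edges also point to the right. If a left vertex $v$ exceeds its limit, reverse a shortest directed path from $v$ to a vertex below its limit. To bound the length, let $X_i$ be the left vertices within directed distance $2i$ of $v$, and let $H_i$ be the right vertices within distance $2i+1$. If none of them is below its limit, counting their out-edges gives
\[
2\alpha|X_i|+\alpha|H_i|\le\alpha(|X_{i+1}|+|H_i|),
\]
so $|X_{i+1}|\ge2|X_i|$. Hence the path exists and has length $O(\log n)$.

Let $\Phi$ be the number of edges on which the two orientations disagree. Over $\Gamma$ updates, insertions and reference flips raise $\Phi$ by $O(\Gamma\log n)$. A reset that flips $d$ edges at a vertex with reference limit $r$ changes $\Phi$ by at most $2r-d$. This is at most $-(1-\eps/2)d$ on the left, and at most $(1-\eps)d$ on the right. Let $F_{\rm L}$ and $F_{\rm R}$ count the flips made by left and right resets. Each edge alternates between the two kinds, starting on the left, so $F_{\rm R}\le F_{\rm L}$. Therefore, at every moment,
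\[
0\le\Phi\le O(\Gamma\log n)-(\eps/2)F_{\rm L}.
\]
So the resets always end, and they make $O(\Gamma\log n)$ flips in total.
\end{proof}

\subsection{Total Runtime}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Use Theorem~\ref{thm:orient}(a) and Lemma~\ref{lm:watch}. An edge is located through the out-lists of its endpoints in time $O(\alpha)$. Each update or flip changes $O(1)$ lists $S_v$, so the packing takes $O(\alpha\log\log n)$ amortized time. After a call to $\Extract$ at total weight $Y$, we call it again $\lfloor\eps\alpha Y\rfloor+1$ updates later. The ratio follows from \eqref{eq:Y} and Corollary~\ref{cor:stale}. Each call takes time $O(\alpha^2Y)$, which is $O(\alpha)$ for each update until the next call. The last call takes time $O(\alpha n)$, as $Y\le4nu$, and is counted as preprocessing.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weighted}]
Fix $\eps=1/10$. Keep each $N[v]$ in buckets by $\lfloor\log_2c_s\rfloor$, with a bit vector of the nonempty buckets. This maintains a vertex $\pi(v)\in N[v]$ of cost at most $2\tau_v$ in constant time per update. Use the lists $S_v$ of Section~\ref{sec:mds}, and let $u_v$ be the largest power of $\beta$ that is at most $c_{\pi(v)}/D$. Reinsert $v$ whenever $S_v$ or $u_v$ changes. As above, the amortized time is $O(\alpha\log\log n)$.

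By Lemma~\ref{lm:basic}, $T\cup\{\pi(v):y_v=u_v\}$ is a dominating set of cost at most $fY+\beta DY=O(\alpha Y)$. The out-neighbors of $s$ weigh at most $2c_s$ in total, so the settled weight in $N[s]$ is at most $4c_s$. Hence $(1-2\eps)Y\le4\,\OPT$.
\end{proof}

\section{Worst-Case Runtime Analysis}\label{sec:worst}

We return to unit costs. We store all memory in balanced trees with path copying~\cite{DSST89}. A read or write then takes $O(\log n)$ time, and a copy of an entire data structure takes $O(1)$ time. Below, $\tilde O$ hides $\poly(\log n)$ factors. We use Theorem~\ref{thm:orient}(b), so an edge update causes $\tilde O(1)$ element insertions and deletions, which we call \emph{operations}. Within one edge update, the deletions come first.

\subsection{The Packing}

\begin{lemma}\label{lm:packwc}
Invariants~\ref{inv:room}--\ref{inv:error} can be maintained in worst-case time $\tilde O(\alpha)$ per operation.
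\end{lemma}
\begin{proof}
The \emph{thresholds} are the $O(\log n)$ powers of $\beta$ between $\min(u,\frac1{4n})/(\beta K)$ and $\beta u$. For each threshold $t$, a process $J_t$ works on its own copy of the structure. It executes the operations in order. After each one, it rebuilds at critical thresholds $t'\ge t$ until none is left. It may fall behind the input.

When an operation arrives, every process gets the same time budget, specified below. Then we take the least $t$ for which $J_t$ has caught up. Its state becomes the \emph{current} state, and every $J_{t'}$ with $t'\ge t$ restarts from a copy of it. By Lemmas~\ref{lm:update} and~\ref{lm:rebuild}, every current state satisfies Invariants~\ref{inv:room} and~\ref{inv:cover}.

Fix $t$. Let $M_0$ be the value of $M(t)$ at the last restart of $J_t$, and let $j$ be the number of operations since then. Each rebuild of $J_t$ costs $\tilde O(\alpha)$ per erroneous record of weight at least $t$ that it removes. So the work needed by $J_t$ is at most $w(M_0+j)$ for some $w=\tilde O(\alpha)$. We set the budget to $w(1+2/\eta)$. A process that catches up is restarted, so at the end of each step either $j=0$ or $w(1+2/\eta)j<w(M_0+j)$. In both cases
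\[
j\le\eta M_0/2 .
\]
For $t=\beta u$ we have $M_0=0$, so some process catches up in every step.

All $J_{t'}$ with $t'\ge t$ restarted together with $J_t$. So the current state arises from the starting state of $J_t$ by $j$ operations and by rebuilds at thresholds at least $t$. In the starting state, $U(Kt)\le\eta M_0$. Rebuilds never increase $U(Kt)$, so now $U(Kt)\le\eta M_0+j\le\frac32\eta M_0$. Rebuilds at thresholds at least $t$ lower $M(t)$ only by discarding dead records of weight at least $Kt$. At most $\frac32\eta M_0$ records have been discarded, so now $M(t)\ge\frac34M_0$. Hence
\[
U(Kt)\le2\eta M(t)
\]
in the current state.

At the least threshold, this shows that the current state has at most $2n$ records. So every copy has at most $4n$ records, and inductively all weights stay at least $\min(u,\frac1{4n})$. The displayed bound therefore holds for all $t>0$, and \eqref{eq:integral} gives $Z\le2\eps Y$.
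\end{proof}

\subsection{Watch Lists}

\begin{lemma}\label{lm:watchwc}
Watch lists of size $O(\alpha\log n)$ can be maintained in worst-case time $\tilde O(\alpha)$ per operation.
\end{lemma}
\begin{proof}
Put the out-neighbors of $v$ in $L(v)$. It remains to place each $s$ in the lists of all but $(1+\eps)\alpha$ of its own out-neighbors. The \emph{star} of $s$ consists of the edges of $B$ between right $s$ and these out-neighbors. Each operation creates or removes one star.

Any collection of stars that are present at the same time can be handled in linear time, by peeling. Repeatedly remove a right vertex of degree at most $(1+\eps)\alpha$, or a left vertex of degree at most $2\alpha/\eps$. A removed left vertex lists its remaining neighbors. Then each $s$ is missed by at most $(1+\eps)\alpha$ lists. The peeling never gets stuck. Indeed, suppose that $h$ edges and $k$ left vertices remain, and all right degrees exceed $(1+\eps)\alpha$. Then $h\le\alpha k+h/(1+\eps)$, so $h\le2\alpha k/\eps$.

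We now apply the logarithmic method~\cite{OL81}, with layers $i=0,\dots,\lceil\log_2n\rceil$. Every $2^i$ operations, layer $i$ takes a snapshot of the present stars of age at most $2^{i+2}$. The top layer takes all present stars. The layer peels its snapshot during the next $2^i$ operations, and the result is used during the $2^i$ operations after that. Each layer spends $\tilde O(\alpha)$ time per operation.

The result in use at layer $i$ handles every present star of age between $2^{i+1}$ and $2^{i+2}$, and the top layer handles all older ones. The $O(1)$ youngest stars are listed by all their left vertices. We let $L(v)$ be the union of all these lists. Outdated entries are allowed by the definition of watch lists.
\end{proof}

\subsection{Total Runtime}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By Lemmas~\ref{lm:packwc} and~\ref{lm:watchwc}, the packing and the watch lists take $\tilde O(\alpha)$ time per edge update. We run $\Extract$ in the background, on a copy of all structures. If this copy has total weight $Y$, we spread the $\tilde O(\alpha^2Y)$ work over the present update and the next $\lfloor\eps\alpha Y\rfloor$ updates. The output pointer then moves to the new list $Q$, extended by the endpoints of all edges updated since the copy was taken. The next run starts at the following update.

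Suppose the solution in use comes from a copy taken $j$ updates ago. Then $j\le\eps\alpha(Y_1+Y_2)$, where $Y_1$ belongs to that copy and $Y_2$ to the run in progress, if any. By \eqref{eq:Y} and Lemma~\ref{lm:stable}, both are at most $2(\Pi+2j/\alpha)$ for the current $\Pi$. So $(1-8\eps)j\le4\eps\alpha\Pi$, and Corollary~\ref{cor:stale} applies.
\end{proof}

\section{Conclusions and Future Work}\label{sec:conclusion}

Under the unique games conjecture, the best ratio for MDS at arboricity $\alpha\ge3$ is exactly $\alpha$, and for unit costs it can be approached dynamically. Several questions remain.

Can the dynamic ratio $(1+\eps)\alpha$ be achieved for arbitrary costs? Sections~\ref{sec:round} and~\ref{sec:packing} allow them, but the periodic recomputation relies on Lemma~\ref{lm:stable}.

Can the update time be reduced to $O(\alpha)$? In our amortized bounds, all dependence on $n$ comes from the two orientations, so any improvement there carries over.

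Finally, at arboricity $2$ the best ratio for MDS is still not determined by our results, even in the static setting.

{\small
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}
\bibitem{BU17} N.~Bansal and S.~W.~Umboh. Tight approximation bounds for dominating set on graphs of bounded arboricity. \emph{Inf. Process. Lett.}, 2017.
\bibitem{BE85} R.~Bar-Yehuda and S.~Even. A local-ratio theorem for approximating the weighted vertex cover problem. \emph{Ann. Discrete Math.}, 1985.
\bibitem{BHN19} S.~Bhattacharya, M.~Henzinger and D.~Nanongkai. A new deterministic algorithm for dynamic set cover. \emph{FOCS}, 2019.
\bibitem{BHNW21} S.~Bhattacharya, M.~Henzinger, D.~Nanongkai and X.~Wu. Dynamic set cover: improved amortized and worst-case update time. \emph{SODA}, 2021.
\bibitem{BNPZ26} B.~Bosek, W.~Nadara, M.~Pilipczuk and A.~Zych-Pawlewicz. Dynamic domination and independence in sparse graphs. arXiv:2607.22384, 2026.
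\bibitem{BF99} G.~S.~Brodal and R.~Fagerberg. Dynamic representations of sparse graphs. \emph{WADS}, 1999.
\bibitem{Bub15} S.~Bubeck. Convex optimization: algorithms and complexity. \emph{Found. Trends Mach. Learn.}, 2015.
\bibitem{BS26} A.~Bukov and S.~Solomon. Dynamic dominating set in uniformly sparse graphs. arXiv:2607.24514, 2026.
\bibitem{BSZ25} A.~Bukov, S.~Solomon and T.~Zhang. Nearly optimal dynamic set cover: breaking the quadratic-in-$f$ time barrier. \emph{SODA}, 2025.
\bibitem{CCH24} C.~Chekuri, A.~B.~Christiansen, J.~Holm, I.~van der Hoog, K.~Quanrud, E.~Rotenberg and C.~Schwiegelshohn. Adaptive out-orientations with applications. \emph{SODA}, 2024.
\bibitem{DGI22} M.~Dory, M.~Ghaffari and S.~Ilchi. Near-optimal distributed dominating set in bounded arboricity graphs. \emph{PODC}, 2022.
\bibitem{DSST89} J.~Driscoll, N.~Sarnak, D.~Sleator and R.~Tarjan. Making data structures persistent. \emph{J. Comput. Syst. Sci.}, 1989.
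\bibitem{It26} \emph{Dynamic edge orientation in iterated logarithmic time.} arXiv:2612.13679, 2026.
\bibitem{Or26} \emph{Dynamic graph orientation in $O(\log\log n)$ amortized time.} arXiv:2612.09982, 2026.
\bibitem{GP13} M.~Gupta and R.~Peng. Fully dynamic $(1+\eps)$-approximate matchings. \emph{FOCS}, 2013.
\bibitem{HW26} S.~Hiken and N.~Wein. Dynamic edge orientation on low-arboricity graphs: breaking the $\log n$ barrier. arXiv:2611.10161, 2026.
\bibitem{HIPS19} N.~Hjuler, G.~F.~Italiano, N.~Parotsidis and D.~Saulpic. Dominating sets and connected dominating sets in dynamic graphs. \emph{STACS}, 2019.
\bibitem{OL81} M.~Overmars and J.~van Leeuwen. Worst-case optimal insertion and deletion methods for decomposable searching problems. \emph{Inf. Process. Lett.}, 1981.
\bibitem{SS12} R.~Saket and M.~Sviridenko. New and improved bounds for the minimum set cover problem. \emph{APPROX}, 2012.
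\bibitem{SU23} S.~Solomon and A.~Uzrad. Dynamic $((1+\eps)\ln n)$-approximation algorithms for minimum set cover and dominating set. \emph{STOC}, 2023.
\bibitem{SUZ24} S.~Solomon, A.~Uzrad and T.~Zhang. A lossless deamortization for dynamic greedy set cover. \emph{FOCS}, 2024.
\bibitem{Sun21} H.~Sun. An improved approximation bound for minimum weight dominating set on graphs of bounded arboricity. \emph{WAOA}, 2021.
\end{thebibliography}}

\appendix
\section{Glossary}

\begin{center}
\begin{tabular}{|l|p{11.5cm}|}
\hline
\textbf{Notation} & \textbf{Meaning}\\ \hline
$D$ & Out-degree bound of the maintained orientation.\\ \hline
$\Pi$ & Largest total of a packing whose values are at most $1/\alpha$.\\ \hline
$\beta,K,\eta$ & $\beta=1+\eps$; $K$ is the least power of $\beta$ that is at least $2/\eps$; $\eta=\eps/K$.\\ \hline
$y_e,u_e,S_e$ & Weight, cap and list of sets of the record $e$.\\ \hline
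$Y,Z$ & Total weight of all records, and of the erroneous records.\\ \hline
$M(t),U(t)$ & Number of records, and of erroneous records, of weight at least $t$.\\ \hline
$W_s,b_s$ & Total weight of the records in $s$, and the offer of $s$.\\ \hline
$T,R$ & Tight sets and residual vertices.\\ \hline
$c'_s,P$ & Costs and LP value of the residual instance.\\ \hline
$L(v)$ & Watch list of $v$.\\ \hline
\end{tabular}
\end{center}

\end{document}
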